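\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\floor}[1]{\lfloor#1\rfloor}

\title{Exact sensitivity analysis for mixed integer quadratic programming}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how the optimum of a mixed integer quadratic program, convex or not, depends on its right-hand side $b$ and its linear cost $c$. We show that a finite list of rounding formulas, built from the constraint matrix and the Hessian alone, yields an optimal solution for every $(b,c)$ for which one exists. Each formula rounds a linear function of $(b,c)$ in a unimodular coordinate system and adds an offset of size at most $2p^4$, where $p$ is the number of integer variables. For a fixed number $n$ of variables, $m$ constraints and $\varphi$-bit coefficients, the list has $O(m^n\varphi^p)$ entries and can be computed in polynomial time. The exponent $p$ cannot be lowered below $p-1$. This carries the rounding formulas of parametric integer linear programming over to arbitrary quadratic objectives. Letting the Hessian change as well leads to cubic objectives. We prove that a cubic polynomial can be minimized over the integer points of a polytope in polynomial time in every fixed dimension. Since quartics are NP-hard already in the plane, this completes the classification of that problem by degree.
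\end{abstract}

\noindent\textbf{Keywords:} Sensitivity Analysis $\cdot$ Mixed Integer Quadratic Programming $\cdot$ Parametric Integer Programming $\cdot$ Fixed Dimension.

\noindent\textbf{Mathematics Subject Classification:} 90C11 $\cdot$ 90C20 $\cdot$ 90C31 $\cdot$ 90C60.

\section{Introduction.}
This paper concerns the value function of a mixed integer quadratic program (MIQP):
\begin{equation}\label{eq:MIQP}
\begin{aligned}
z(b,c):=\inf\ & x^\top Qx+2c^\top x\\
\text{s.t. }\ & Ax\le b,\\
& x\in\Z^p\times\R^{n-p}.
\end{aligned}
\end{equation}
The matrix $A\in\Z^{m\times n}$ and the symmetric matrix $Q\in\Z^{n\times n}$ are given, while $b\in\R^m$ and $c\in\R^n$ vary. We make no convexity assumption. We do assume that $A$ has rank $n$, which holds whenever $x\ge0$ is among the constraints. Mixed binary quadratic programs are the case in which the integer variables are confined to $[0,1]$.

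When one model is solved again and again with new demands or prices, one would like to do the expensive work only once. Cifuentes, Dey and Xu~\cite{CDX} studied this for mixed binary programs with changing $b$. From the copositive dual of Burer's reformulation~\cite{Burer} they obtain a quadratic function of $b$ that lies below $z$. For convex objectives or bounded feasible regions it can be made arbitrarily accurate at one chosen $b$. They also show that the change in $z$ is NP-hard to approximate, so no cheap exact answer can be expected in growing dimension. A structural question remains: what kind of function is $z$, and can one object, computed from $A$ and $Q$ alone, give it exactly for all $b$ and $c$?

For linear objectives the answer is classical. Gomory~\cite{Gomory} found the eventual periodicity of optimal solutions, and Blair and Jeroslow~\cite{BJ} gave a closed form for the value function. Cook et al.~\cite{CGST} bounded the distance between integer and continuous optima in terms of $n$ and the subdeterminants of $A$; see~\cite{PWW,CKPW} for refinements. In fixed dimension, Kannan~\cite{Kannan92} and Eisenbrand and Shmonin~\cite{ES} compute in polynomial time a list of rounding formulas in $b$ that finds a feasible integer point whenever there is one.

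Much less is known for quadratic objectives. The bound of Cook et al.\ extends to separable convex ones~\cite{GS} and fails for concave ones~\cite{DM}. Even a single instance in fixed dimension was long an open problem beyond the plane~\cite{DW}, until Ari and Hildebrand~\cite{AH} announced a polynomial-time algorithm for pure integer quadratic programs. For cubic objectives, polynomial-time solvability was known in the plane~\cite{DHWZ} and, to our knowledge, was open in every dimension $n\ge3$.

We answer the structural question for every MIQP, and we settle the cubic case over polytopes. Both proofs compare an optimal point $x$ with pairs of feasible points $x\pm g$. This comparison has a long history. Together with a dyadic classification of slacks, it bounds the number of vertices of integer hulls~\cite{HL,CHKM}. Lokshtanov~\cite{Lok} and Zemmer~\cite{Zemmer} use it to bound the gradient of a quadratic with small coefficients. As we recall it, the algorithm of~\cite{AH} covers the polytope by cells of comparable slacks, discards a cell if an integer displacement has negative curvature, and runs an integer cutting-plane search in the other cells. We cite that preprint from memory, use no result from it, and claim no novelty for solving a single quadratic instance.

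Two ingredients are, to our knowledge, new. The first is a procedure that chooses the vectors $g$ without looking at $b$ or $c$. The second is a curvature cut that extends the cell-by-cell search to cubics.

Section~\ref{sec:main} states the results. Sections~\ref{sec:formulas}, \ref{sec:cubic} and~\ref{sec:limits} contain the proofs, and section~\ref{sec:conclude} lists open questions.

\section{Main results.}\label{sec:main}
\paragraph{Notation.} We write $\theta=[b;c]\in\R^{m+n}$ for the parameter vector, $a_i^\top$ for the $i$-th row of $A$, and
\[
f(x)=x^\top Qx+2c^\top x,\qquad q(g)=g^\top Qg .
\]
Floors of vectors are taken entrywise. We let $\varphi$ be the least positive integer such that $n|\alpha|\le2^\varphi$ for every entry $\alpha$ of $A$ and $Q$. Thus $\varphi$ does not depend on $\theta$. An optimal solution is \emph{extreme} if it is not the midpoint of two distinct optimal solutions.

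\subsection{Rounding formulas.}
The program $\min\{\kappa x^2+2cx: 0\le x\le b,\ x\in\Z\}$ is solved by $0$, by $\floor{b}$ or, if $\kappa>0$, by $\floor{-c/\kappa}$ or $\floor{-c/\kappa}+1$. Our first theorem says that every MIQP behaves like this example.

\begin{theorem}[Rounding formulas]\label{thm:main}
There is a list $\LL$ of triples $(V,T,H)$ of rational matrices, depending only on $A$, $Q$ and $p$, with the following properties.
\begin{enumerate}[label=(\alph*)]
\item For every $\theta\in\R^{m+n}$ for which \eqref{eq:MIQP} has an optimal solution, some optimal solution has the form
\begin{equation}\label{eq:formula}
x=V\bigl(\floor{T\theta}+e\bigr)+H\theta,\qquad (V,T,H)\in\LL,\quad e\in\Z^p,\quad\norm{e}_\infty\le2p^4 .
\end{equation}
Here $V$ is $n\times p$, its first $p$ rows form a unimodular matrix, and the first $p$ rows of $H$ are zero.
\item $|\LL|\le(2m)^n(Kn^3\varphi)^p$ for an absolute constant $K$. All entries of the matrices have encoding length polynomial in $n$ and $\varphi$.
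\item For fixed $n$, the list can be computed in time polynomial in $m$ and $\varphi$.
\end{enumerate}
\end{theorem}

Call the points \eqref{eq:formula} the \emph{candidates} for $\theta$. Their first $p$ coordinates are integers. So whenever the optimum exists,
\begin{equation}\label{eq:value}
z(b,c)=\min\{f(x): x\text{ is a candidate for }\theta,\ Ax\le b\}.
\end{equation}
For fixed $n$, evaluating \eqref{eq:value} takes $O(m|\LL|)$ arithmetic operations, comparisons and floors, however large $b$ and $c$ are.

Part (a) is also a proximity theorem. In one of the listed unimodular coordinate systems, the integer part of an optimal solution lies within $2p^4+1$ of a linear function of $\theta$. This radius involves neither $A$ nor $Q$, and it holds for nonconvex objectives.

\begin{corollary}\label{cor:main}
Consider rational parameter vectors.
\begin{enumerate}[label=(\alph*)]
\item If $z(\theta)$ is finite, then it is attained, and so \eqref{eq:value} holds.
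\item Let $\theta(t)=\theta_0+t\theta_1$ and suppose that $z(\theta(t))$ is finite for all large integers $t$. There is a modulus $D$ such that, on each residue class modulo $D$ and for all large $t$, the value $z(\theta(t))$ is a polynomial in $t$ of degree at most two, attained at a point that is affine in $t$.
\item For fixed $n$, one can in polynomial time solve \eqref{eq:MIQP} or decide that it is infeasible or unbounded.
\end{enumerate}
\end{corollary}

Part (b) extends Gomory's periodicity to all MIQPs. For pure integer programs, part (c) is the statement announced in~\cite{AH}.

\subsubsection{Proof sketch for Theorem~\ref{thm:main}:}
Suppose $p=n$, and let $x$ be an extreme optimal solution. We collect slabs that contain $x$, have known normals and widths, and have centers that are linear in $\theta$. A constraint whose slack is known up to a factor of two gives such a slab. So does an integer vector $g$ with $x\pm g$ feasible, because optimality bounds the derivative of $f$ along $g$ by $q(g)$.

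Guessing the slacks of at most $n$ constraints tells us that all integer vectors that are short for the current slabs are of this kind. We find such a vector, add its slab and repeat. Each round doubles a determinant, so soon no short vector is left. The intersection of the slabs is then thin along every vector of some lattice basis, and rounding its center gives \eqref{eq:formula}. The details are in section~\ref{sec:formulas}.

\subsection{Changing the quadratic term.}
Suppose now that $b$, $c$ and $Q$ all depend affinely on a vector $u$ ranging over the mixed integer points of a polytope. Best-case sensitivity analysis, in the sense of Xu and Burer~\cite{XB}, asks for the smallest optimal value over all $u$. This is the minimization of a cubic polynomial in $(u,x)$ under linear constraints. Formulas like \eqref{eq:formula} do not exist for cubics: the minimizer of $x^3-3cx$ over the nonnegative integers grows like $\sqrt c$. Polynomial-time solvability nevertheless survives.

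\begin{theorem}[Cubic objectives]\label{thm:cubic}
Fix $n$. Let $P\subseteq\R^n$ be a polytope given by rational inequalities, and let $F$ be a rational polynomial of degree at most three.
\begin{enumerate}[label=(\alph*)]
\item In polynomial time one can find a minimizer of $F$ over $P\cap\Z^n$, or decide that this set is empty.
\item If $P\cap(\Z^p\times\R^{n-p})\ne\emptyset$, one can find a point of this set whose value is within $\epsilon$ of the minimum, in time polynomial in the input size and $\log(1/\epsilon)$.
\end{enumerate}
\end{theorem}

Minimizing a quartic over the integer points of a rectangle is NP-hard~\cite{DHKW06}. Hence, for every fixed $n\ge2$ and unless $\mathrm P=\mathrm{NP}$, polynomials of degree $d$ can be minimized over the integer points of polytopes in polynomial time if and only if $d\le3$.

\subsubsection{Proof sketch for Theorem~\ref{thm:cubic}:}
The curvature $g^\top\nabla^2F(x)g$ of a cubic is affine in $x$. Ahmadi and Zhang~\cite{AZ} exploit this for local minima of continuous problems. Consider a cell of points with comparable slacks that contains an optimum $x^*$. At $x^*$ the curvature is nonnegative along every integer displacement within the cell. At another integer point $x$ of the cell we test the same condition using Theorem~\ref{thm:main}. If it fails along $g$, then the curvature along $g$ is a linear function separating $x$ from $x^*$. If it holds, then $F$ is convex on the segment from $x$ to $x^*$, and the gradient gives a valid cut. The details are in section~\ref{sec:cubic}.

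\subsection{How far can these results be pushed?}
\begin{theorem}[Limits]\label{thm:limits}\
\begin{enumerate}[label=(\alph*)]
\item Fix $n=p\ge2$. There are matrices $A$ with $m$ bounded and $\varphi$ arbitrarily large such that, already for $Q=0$, every list satisfying Theorem~\ref{thm:main}(a) has $\Omega(\varphi^{p-1})$ entries.
\item Worst-case sensitivity analysis is hard. It is NP-hard to maximize $z$ when two right-hand sides range over the integer points of a rectangle, even with one binary and four continuous variables.
\item If one entry of a constraint may also depend on the parameter, then best-case sensitivity analysis is NP-hard with two variables and one integer parameter.
\end{enumerate}
\end{theorem}

Part (b) marks a difference from integer linear programming, where the worst case can be computed in polynomial time in fixed dimension~\cite{Kannan92,ES}.

\begin{remark}
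The list is exponential in $n$, as Theorem~\ref{thm:limits}(a) requires. For a general program with only binary integer variables it does not improve on enumeration, so it does not replace the bounds of~\cite{CDX} on large unstructured instances. It does cover binary programs with a fixed number of classes of interchangeable variables. The class sums are then general integer variables and the class sizes are right-hand sides, so one list serves all sizes.
\end{remark}

\section{Rounding formulas.}\label{sec:formulas}
In this section we prove Theorem~\ref{thm:main} and Corollary~\ref{cor:main}. We use the constants
\[
M=2^\varphi,\qquad\Gamma=M^{8n^2},\qquad\Lambda=M^{11n^2}.
\]
Note that $M\ge\max\{2,n\}$, that every row of $A$ and of $Q$ has $\ell_1$-norm at most $M$, and that $\Lambda\ge2nM\Gamma$. We bound a determinant by the product of the $\ell_1$-norms of its rows. We also use Lenstra's theorem~\cite{Lenstra} that mixed integer linear programs with a fixed number of variables can be solved in polynomial time.

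\subsection{Three lemmas.}
\begin{lemma}\label{lem:extreme}
If \eqref{eq:MIQP} has an optimal solution, then it has an extreme one. If $x$ is an extreme optimal solution, $g\ne0$, and both points $x\pm g$ are feasible, then
\[
q(g)>0\qquad\text{and}\qquad2\,|g^\top(Qx+c)|\le q(g).
\]
\end{lemma}
\begin{proof}
The set $X$ of optimal solutions is closed. As $A$ has rank $n$, the affine function $\sum_i(b_i-a_i^\top x)$ has compact sublevel sets on $\{x:Ax\le b\}$. Its minimizers over $X$ therefore form a nonempty compact set $X'$. Take a point of $X'$ of largest Euclidean norm. If it were the midpoint of two distinct points of $X$, both would lie in $X'$ and one would have larger norm. So it is extreme.

The two numbers $f(x\pm g)-f(x)=q(g)\pm2g^\top(Qx+c)$ are nonnegative, and they are not both zero because $x$ is extreme. Both inequalities follow.
\end{proof}

\begin{lemma}\label{lem:cramer}
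Let $\ell_1,\dots,\ell_n$ maximize $|\det(\ell_1,\dots,\ell_n)|$ within a finite family spanning $\R^n$. Then every member $\ell$ of the family satisfies $|\ell^\top g|\le n\max_j|\ell_j^\top g|$ for all $g\in\R^n$.
\end{lemma}
\begin{proof}
By Cramer's rule, $\ell=\sum_j\lambda_j\ell_j$ with all $|\lambda_j|\le1$.
\end{proof}

\begin{lemma}\label{lem:dual}
Let $L\in\Q^{n\times n}$ be nonsingular, and let $\lambda$ be the minimum of $\norm{Lg}_2$ over $g\in\Z^n\setminus\{0\}$. There is a unimodular matrix $W$ such that every row of $WL^{-1}$ has Euclidean norm at most $n^{3/2}/\lambda$. For fixed $n$ it can be found in polynomial time.
\end{lemma}
\begin{proof}
The rows of $L^{-1}$ are a basis of the lattice dual to $L\Z^n$. By Banaszczyk's transference theorem~\cite{Ban}, the $n$-th successive minimum of this dual lattice is at most $n/\lambda$. The vectors of a Korkin--Zolotarev basis are longer than that minimum by a factor of at most $\frac12\sqrt{n+3}\le\sqrt n$~\cite{LLS}. Such a basis can be computed in polynomial time for fixed $n$~\cite{Kannan87}.
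\end{proof}

\subsection{Constructing the list when $p=n$.}
A \emph{slab} is an inequality $|\ell^\top x-\beta^\top\theta|\le1$ with $\ell\in\Q^n$ and $\beta\in\Q^{m+n}$. We call $\ell$ its \emph{normal}. We use two kinds of slabs:
\begin{align*}
&\text{the \emph{row slab} of }(i,\sigma): &&\bigl|a_i^\top x-b_i\bigr|/\sigma\le1,\\
&\text{the \emph{gradient slab} of }g\in\Z^n\text{ with }q(g)>0: &&\bigl|g^\top Qx+g^\top c\bigr|/q(g)\le1 .
\end{align*}
The gradient slab has normal $\ell=Qg/q(g)$, so that
\begin{equation}\label{eq:one}
\ell^\top g=1 .
\end{equation}

A \emph{label} is a sequence $(i_1,\sigma_1),\dots,(i_k,\sigma_k)$ with $0\le k\le n$ such that $a_{i_1},\dots,a_{i_k}$ are linearly independent and the $\sigma_j$ are powers of two satisfying
\begin{equation}\label{eq:label}
\sigma_{j-1}\le\sigma_j\le\Lambda\sigma_{j-1}\qquad(1\le j\le k),\qquad\text{where }\sigma_0:=1 .
\end{equation}
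The number of labels is at most $\sum_{k=0}^n\bigl(m(11n^2\varphi+1)\bigr)^k\le(24mn^2\varphi)^n$. For each label we run the following procedure, which never reads $\theta$.

\begin{enumerate}[label=\textbf{Step \arabic*.},leftmargin=*]
\item Let $S=\{g\in\R^n:a_{i_j}^\top g=0\text{ for }j\le k\}$. If $q$ is not positive definite on $S$, discard the label. Otherwise use Cramer's rule to compute a basis $g_1,\dots,g_{n-k}$ of $S$ with integer entries of absolute value at most $M^n$. Let $\Sigma$ consist of the $k$ row slabs of the label and the gradient slabs of $g_1,\dots,g_{n-k}$.
\item While there is a nonzero $g\in\Z^n$ with $|\ell^\top g|\le1/(2n)$ for every normal $\ell$ of $\Sigma$, pick one. If $q(g)\le0$, discard the label. Otherwise add the gradient slab of $g$ to $\Sigma$.
\item Choose $n$ slabs of $\Sigma$ whose normals have the largest absolute determinant, and write them as $\norm{Lx-B\theta}_\infty\le1$. Take $W$ from Lemma~\ref{lem:dual}. Output $W$ and $T=WL^{-1}B$.
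\end{enumerate}

Call a nonzero $g\in\Z^n$ \emph{short} for the label if
\begin{equation}\label{eq:short}
\norm{g}_\infty\le\Gamma\sigma_k\qquad\text{and}\qquad|a_{i_j}^\top g|\le\frac{\sigma_j}{2n}\quad(1\le j\le k).
\end{equation}

\begin{lemma}\label{lem:procedure}
For every label the following hold.
\begin{enumerate}[label=(\roman*)]
\item If the label is discarded, then $q(g)\le0$ for some short vector $g$.
\item Every gradient slab in $\Sigma$ comes from a short vector.
\item The normals chosen in Step 1 span $\R^n$, and Step 2 ends after $O(n^4\varphi)$ rounds.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{Step 1.} Let $Z$ be the matrix whose columns are the basis $g_1,\dots,g_{n-k}$ of $S$ given by Cramer's rule. These vectors are short. The integer matrix $Q'=Z^\top QZ$ has entries of absolute value at most $M^{2n+2}$.

Suppose $Q'$ is not positive definite. Let $Q'_j$ be its first leading principal submatrix with $\det Q'_j\le0$, and put $\det Q'_0=1$. Let $u$ be the last column of the adjugate of $Q'_j$, padded with zeros. Then $u_j=\det Q'_{j-1}>0$ and $u^\top Q'u=\det Q'_j\det Q'_{j-1}\le0$. Also $\norm{u}_\infty\le M^{(2n+3)n}$. So $g=Zu$ is a nonzero integer vector of $S$ with $q(g)\le0$ and $\norm g_\infty\le M^{2n^2+4n+1}\le\Gamma$. It is short, which proves (i) for Step 1.

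Suppose instead that $Q'$ is positive definite. A vector $d$ orthogonal to the $n$ initial normals lies in $S$ and satisfies $Z^\top Qd=0$, so $d=0$. Hence these normals span $\R^n$.

\emph{Step 2.} Each initial normal is an integer vector of $\ell_1$-norm at most $M^{n+2}$ divided by a positive integer that is at most $M^{2n+2}\sigma_k$. By Cramer's rule, if $|\ell^\top g|\le1$ for all initial normals, then
\[
\norm g_\infty\le n\cdot M^{n^2+2n}\cdot M^{2n+2}\sigma_k\le\Gamma\sigma_k .
\]
A vector picked in Step 2 satisfies this bound. It also satisfies the second condition in \eqref{eq:short}, since the row slabs belong to $\Sigma$. So it is short, which completes (i) and (ii).

Let $\delta$ be the largest absolute determinant of $n$ normals of $\Sigma$. Initially $\delta\ge(M^{2n+2}\sigma_k)^{-n}$. Since $q(g)$ is a positive integer for each gradient slab, every normal has $\ell_1$-norm at most $nM\Gamma\sigma_k$. Thus $\delta\le(nM\Gamma\sigma_k)^n$ throughout.

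Consider a round that adds the normal $\ell$ for the vector $g$. Let $\ell_1,\dots,\ell_n$ attain $\delta$ before the round, and write $\ell=\sum_j\lambda_j\ell_j$. By \eqref{eq:one},
\[
1=\ell^\top g\le\frac1{2n}\sum_j|\lambda_j| ,
\]
so some $|\lambda_j|\ge2$. Replacing $\ell_j$ by $\ell$ shows that $\delta$ at least doubles. As $\sigma_k\le\Lambda^n$, there are $O(n^4\varphi)$ rounds.
\end{proof}

\subsection{Theorem~\ref{thm:main}: the pure integer case.}
\begin{proposition}\label{prop:pure}
Let $p=n$. For every $\theta$ and every extreme optimal solution $x$, some output $(W,T)$ of the procedure satisfies $\norm{Wx-T\theta}_\infty\le2n^4$.
\end{proposition}
\begin{proof}
\emph{Choosing the label.} Let $s_i=b_i-a_i^\top x\ge0$, and let $\tau_i$ be the smallest number in $\{1,2,4,\dots\}$ that exceeds $s_i$. For $g\in\Z^n$,
\begin{equation}\label{eq:half}
|a_i^\top g|\le\tau_i/2\quad\Longrightarrow\quad|a_i^\top g|\le s_i .
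\end{equation}
Indeed, if $\tau_i\ge2$ then $s_i\ge\tau_i/2$, and if $\tau_i=1$ then the integer $a_i^\top g$ is zero.

Choose $i_1,\dots,i_n$ so that the vectors $a_{i_j}/\tau_{i_j}$ have the largest absolute determinant. Put $\sigma_j=\tau_{i_j}$, ordered so that $\sigma_1\le\dots\le\sigma_n$. By Lemma~\ref{lem:cramer} and \eqref{eq:half}, for $g\in\Z^n$,
\begin{equation}\label{eq:feasible}
|a_{i_j}^\top g|\le\frac{\sigma_j}{2n}\ \text{ for all }j\le n\quad\Longrightarrow\quad x\pm g\text{ are feasible}.
\end{equation}
Let $k$ be the largest index for which \eqref{eq:label} holds. Then $(i_1,\sigma_1),\dots,(i_k,\sigma_k)$ is a label, and $\sigma_j>\Lambda\sigma_k$ for all $j>k$.

\emph{All slabs hold at $x$.} Let $g$ be short for this label. For $j>k$,
\[
|a_{i_j}^\top g|\le M\Gamma\sigma_k\le\frac{\Lambda\sigma_k}{2n}\le\frac{\sigma_j}{2n}.
\]
Together with \eqref{eq:short} and \eqref{eq:feasible}, this shows that $x\pm g$ are feasible. By Lemma~\ref{lem:extreme}, $q(g)>0$ and the gradient slab of $g$ holds at $x$. The row slabs hold because $0\le s_{i_j}<\sigma_j$. By Lemma~\ref{lem:procedure}, the label is not discarded and every slab of $\Sigma$ holds at $x$. In particular $\norm{Lx-B\theta}_2\le\sqrt n$.

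\emph{Rounding.} When Step 2 has ended, every nonzero $g\in\Z^n$ has $|\ell^\top g|>1/(2n)$ for some normal $\ell$ of $\Sigma$. By Lemma~\ref{lem:cramer}, $\norm{Lg}_2\ge\norm{Lg}_\infty>1/(2n^2)$. So by Lemma~\ref{lem:dual} the rows of $WL^{-1}$ have norm at most $2n^{7/2}$. The claim follows from the identity $Wx-T\theta=WL^{-1}(Lx-B\theta)$ and the Cauchy--Schwarz inequality.
\end{proof}

The vector $e=Wx-\floor{T\theta}$ is integral with entries in $[-2n^4,2n^4+1)$. Hence $x=W^{-1}(\floor{T\theta}+e)$ with $\norm e_\infty\le2n^4$, which is \eqref{eq:formula} with $V=W^{-1}$ and $H=0$.

Since $\sigma_k\le\Lambda^n$, all slabs have entries of encoding length polynomial in $n$ and $\varphi$. So do the integer matrix $W=(WL^{-1})L$, its inverse, and $T$. For fixed $n$, each round of Step 2 amounts to $n$ integer linear programs, obtained by adding $g_j\ge1$ for $j=1,\dots,n$. Step 3 can be done by enumeration and Lemma~\ref{lem:dual}. Together with Lemma~\ref{lem:extreme}, this proves Theorem~\ref{thm:main} for $p=n$.

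\subsection{Theorem~\ref{thm:main}: continuous variables.}
Write $x=[y;w]$ with $y\in\Z^p$, and split $A=(A^y,A^w)$, $Q$ and $c$ accordingly. For a set $J$ of at most $n-p$ rows, consider the linear system
\begin{equation}\label{eq:kkt}
\begin{bmatrix}Q_{ww}&(A^w_J)^\top\\A^w_J&0\end{bmatrix}
\begin{bmatrix}w\\\mu\end{bmatrix}=
\begin{bmatrix}-c_w-Q_{wy}y\\b_J-A^y_Jy\end{bmatrix}.
\end{equation}
Call $J$ \emph{regular} if the matrix is nonsingular. Solving for $w$ then gives $x=E_Jy+H_J\theta$, where the first $p$ rows of $E_J$ form the identity and those of $H_J$ vanish. The next lemma is a form of Vavasis' description of optimal solutions of quadratic programs~\cite{Vavasis}.

\begin{lemma}\label{lem:face}
Let $w$ be an extreme optimal solution of the continuous program obtained by fixing $y$. Then $[y;w]=E_Jy+H_J\theta$ for some regular $J$.
\end{lemma}
\begin{proof}
Let $I$ be the set of rows that are tight at $x=[y;w]$. Choose $J\subseteq I$ such that the rows of $A^w_J$ form a basis of the row space of $A^w_I$. If $A^w_Jv=0$ and $v\ne0$, then $w\pm tv$ are feasible for all small $t>0$. Applying Lemma~\ref{lem:extreme} to the continuous program gives $v^\top Q_{ww}v>0$ and, as $t\to0$, also $v^\top(Qx+c)_w=0$.

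The second fact says that \eqref{eq:kkt} holds for some $\mu$. The first makes the matrix nonsingular: a kernel vector $[v;\mu]$ has $A^w_Jv=0$ and $v^\top Q_{ww}v=0$, so $v=0$, and then $\mu=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
There are at most $(m+1)^{n-p}$ regular sets $J$. If $p=0$, Lemmas~\ref{lem:extreme} and~\ref{lem:face} already give the theorem, so let $p\ge1$. For a regular $J$, let $D$ be the absolute determinant of the matrix in \eqref{eq:kkt}. Substituting $x=E_Jy+H_J\theta$ in \eqref{eq:MIQP} and scaling gives, up to an additive constant, a pure integer program in $y$ with data
\[
A'=DAE_J,\qquad Q'=D^2E_J^\top QE_J,\qquad b'=D(b-AH_J\theta),\qquad c'=D^2E_J^\top(QH_J\theta+c).
\]
The matrices $A'$ and $Q'$ are integral, do not depend on $\theta$, and have entries of $O(n\varphi)$ bits. The matrix $A'$ has rank $p$. Moreover $[b';c']=N_J\theta$ for a rational matrix $N_J$. For each output $(W,T')$ of the procedure applied to $(A',Q')$, put the triple $(E_JW^{-1},\,T'N_J,\,H_J)$ into $\LL$. Parts (b) and (c) follow from the pure integer case.

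For (a), let $x=[y;w]$ be an extreme optimal solution. Then $w$ is an extreme optimal solution for fixed $y$, so Lemma~\ref{lem:face} provides a regular $J$. The map $y'\mapsto E_Jy'+H_J\theta$ is affine and injective, sends feasible points of the pure program to feasible points of \eqref{eq:MIQP}, and preserves the order of objective values. Hence $y$ is an extreme optimal solution of the pure program, and Proposition~\ref{prop:pure} gives \eqref{eq:formula}.
\end{proof}

\subsection{Corollary~\ref{cor:main}: rational data.}
\begin{proof}
(a) A quadratic function that is bounded below on a nonempty polyhedron attains its minimum there~\cite{FW}. So by Lemmas~\ref{lem:extreme} and~\ref{lem:face}, $z(\theta)$ is an infimum of numbers of the form $f(E_Jy+H_J\theta)$ taken at feasible points, with $y\in\Z^p$. For rational $\theta$ these numbers have a common denominator. A finite infimum is therefore attained.

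(b) Choose $D$ such that $DT\theta_1$ is integral for every $T$ in the list. On a residue class modulo $D$, each of the finitely many candidates is affine in $t$. It is thus either feasible for all large $t$ or infeasible for all large $t$, and its value is a polynomial in $t$ of degree at most two. Among finitely many polynomials, one is smallest for all large $t$. Now apply \eqref{eq:value}.

(c) Test feasibility by Lenstra's algorithm, and suppose the program is feasible. If no candidate is feasible, the program is unbounded by (a). Otherwise let $\tilde x$ be the best feasible candidate. By (a), $\tilde x$ is optimal unless the program is unbounded, and the latter happens if and only if some feasible point has $f(x)\le f(\tilde x)-1$.

Del Pia, Dey and Molinaro~\cite{DDM} proved that a solvable rational system of linear inequalities and one quadratic inequality in mixed integer variables has a solution of polynomial encoding length. So it suffices to look for such a point in a box of polynomial encoding length. With that box added, the program is bounded and \eqref{eq:value} solves it.
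\end{proof}

\section{Cubic objectives.}\label{sec:cubic}
In this section we prove Theorem~\ref{thm:cubic}. Throughout, $n$ is fixed.

\subsection{Searching with integer queries.}
The following is a version of Lenstra's recursion~\cite{Lenstra} in which cuts are requested only at integer points; see~\cite{BO} for related methods. We include the proof because our cuts do not come from a convex function.

\begin{lemma}\label{lem:search}
Let $C\subseteq\R^n$ be a rational polytope. Suppose that a polynomial-time routine assigns a vector $v(x)\in\Z^n$ to each $x\in C\cap\Z^n$. Then one can compute in polynomial time a set $Y\subseteq C\cap\Z^n$ such that every $y\in C\cap\Z^n$ satisfies $v(x)^\top(y-x)\ge0$ for some $x\in Y$.
\end{lemma}
\begin{proof}
We use two classical facts. A convex body in $\R^k$ with no integer point has lattice width at most a constant $\omega(k)$~\cite{KL}. A closed halfspace containing the centroid of a convex body contains at least a third of its volume~\cite{Grunbaum}.

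We process polytopes $R\subseteq C$ recursively, starting with $C$. Let $k=\dim R$. If $R$ is empty or its affine hull has no integer point, stop. If $k=0$, add the point to $Y$ and stop. Otherwise identify the integer points of the affine hull with $\Z^k$, and measure volume and width there.

While $R$ has dimension $k$ and lattice width greater than $2\omega(k)$, do the following. Let $\bar x$ be the centroid of $R$. The body $\frac12(R+\bar x)$ has width greater than $\omega(k)$, so it contains an integer point $x$. Add $x$ to $Y$, and replace $R$ by
\[
R\cap\{y:v(x)^\top(y-x)\le-1\}.
\]
Each integer point removed has the required property. When the loop ends, either $R$ has lower dimension and we recurse on it, or its integer points lie on at most $2\omega(k)+1$ parallel hyperplanes and we recurse on these slices.

To bound the number of rounds, write $x=\frac12(r+\bar x)$ with $r\in R$. For every $r'\in R$ with $v(x)^\top(r'-\bar x)\ge0$, the point $\frac12(r+r')=x+\frac12(r'-\bar x)$ lies in $R$ and is removed. So each round removes at least a fraction $2^{-k}/3$ of the volume. While the loop runs, every translate of $R$ contains an integer point, so $R$ has volume at least one. Hence there are polynomially many rounds.

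All queries are integer points of $C$, so the cuts have polynomial size. Vertices and centroids can be computed in polynomial time in fixed dimension, and Lenstra's algorithm finds the point $x$ and a direction of least width. The recursion has depth at most $n$ and bounded branching, so the total time is polynomial.
\end{proof}

\subsection{Theorem~\ref{thm:cubic}(a): integer variables.}
\begin{proof}
After scaling, $P=\{x:Ax\le b\}$, and $A$, $b$ and $F$ are integral. We may assume that $P\cap\Z^n\neq\emptyset$ and that $A$ has no zero row. At points of $P\cap\Z^n$ the slacks $s_i(x)=b_i-a_i^\top x$ are integers in $[0,2^\psi)$, where $\psi$ is polynomial in the input size.

\emph{Cells.} The \emph{type} of $x\in P\cap\Z^n$ is the vector $\tau$ with $\tau_i=0$ if $s_i(x)=0$, and with $\tau_i$ the largest power of two not exceeding $s_i(x)$ otherwise. Points of different types are separated by one of the hyperplanes $s_i=2^j-\frac12$, $0\le j\le\psi$. So there are at most $(m(\psi+1)+1)^n$ types. They can be listed in polynomial time by fixing $\tau_1,\tau_2,\dots$ in turn and keeping only the partial types that some integer point of $P$ realizes. For each type define
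\begin{align*}
C_\tau&=\{x: s_i(x)=0\text{ if }\tau_i=0,\ \ \tau_i\le s_i(x)\le2\tau_i-1\text{ if }\tau_i>0\}\subseteq P,\\
G_\tau&=\{g\in\Z^n:|a_i^\top g|\le\tau_i\text{ for all }i\}.
\end{align*}
The set $G_\tau$ is finite because $A$ has rank $n$. For $x,x'\in C_\tau\cap\Z^n$ and $g\in G_\tau$ we have
\begin{equation}\label{eq:cell}
x\pm g\in P\qquad\text{and}\qquad x'-x\in G_\tau .
\end{equation}

\emph{Cuts.} Put $h_g(x)=g^\top\nabla^2F(x)g$. Since $F$ has degree at most three, $h_g$ is an affine function of $x$, and
\begin{equation}\label{eq:second}
F(x+g)+F(x-g)-2F(x)=h_g(x).
\end{equation}
Given $x\in C_\tau\cap\Z^n$, minimize $h_g(x)$ over $g\in G_\tau$. This is a bounded integer quadratic program in $g$, so Theorem~\ref{thm:main} solves it in polynomial time. Define
\[
v(x)=\begin{cases}-\nabla h_g&\text{if the minimizer $g$ found has }h_g(x)<0,\\ \nabla F(x)&\text{otherwise.}\end{cases}
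\]
Apply Lemma~\ref{lem:search} to each cell with this routine, and return the best point in any of the resulting sets $Y$.

\emph{Correctness.} Let $x^*$ be a minimizer and $\tau$ its type. By \eqref{eq:cell} and \eqref{eq:second},
\begin{equation}\label{eq:curv}
h_g(x^*)\ge0\qquad\text{for all }g\in G_\tau .
\end{equation}
We claim that $v(x)^\top(x^*-x)<0$ for every $x\in C_\tau\cap\Z^n$ that is not a minimizer.

In the first case of the definition of $v$, we have $v(x)^\top(x^*-x)=h_g(x)-h_g(x^*)<0$ by \eqref{eq:curv}.

In the second case, let $d=x^*-x$, which lies in $G_\tau$ by \eqref{eq:cell}. Then $h_d(x)\ge0$, and $h_d(x^*)\ge0$ by \eqref{eq:curv}. The second derivative of $t\mapsto F(x+td)$ is $h_d(x+td)$, which is affine in $t$ and hence nonnegative on $[0,1]$. By convexity on this segment, $\nabla F(x)^\top d\le F(x^*)-F(x)<0$. This proves the claim.

The set $Y$ for the cell $C_\tau$ contains a point $x$ with $v(x)^\top(x^*-x)\ge0$. By the claim, this point is a minimizer.
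\end{proof}

\subsection{Theorem~\ref{thm:cubic}(b): continuous variables.}
\begin{proof}
We use the grid approximation of De Loera et al.~\cite{DHKW08}. Take $A$ and $b$ integral and $p<n$. Let $D$ be the product of the absolute values of all nonzero maximal minors of $A^w$. For fixed $n$ it has polynomial encoding length.

Let $[y^*;w^*]$ be a minimizer. The vertices of the polytope $\{w:[y^*;w]\in P\}$ lie in $D^{-1}\Z^{n-p}$, and $w^*$ is a convex combination of at most $n+1$ of them. For a positive integer $N$, round all but one of the weights down to multiples of $1/N$, and give the remainder to the last one. This yields a point $w\in(DN)^{-1}\Z^{n-p}$ with $[y^*;w]\in P$ and $\norm{w-w^*}_2\le n\operatorname{diam}(P)/N$.

The diameter of $P$ and the Lipschitz constant of $F$ on $P$ have upper bounds of polynomial encoding length. So some $N$ with $\log N$ polynomial in the input size and $\log(1/\epsilon)$ makes this point $\epsilon$-optimal. Substitute $w=w'/(DN)$ with $w'$ integral, and apply part (a).
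\end{proof}

\section{Lower bounds and hardness.}\label{sec:limits}
\begin{proof}[Proof of Theorem~\ref{thm:limits}]
(a) For fixed $n\ge2$, B\'ar\'any, Howe and Lov\'asz~\cite{BHL} construct rational polyhedra $\{x:Ax\le b\}$ of encoding length at most $\psi$, with a number of facets bounded in terms of $n$, whose integer hulls have $\Omega(\psi^{n-1})$ vertices. After scaling, $A$ is integral and $\varphi=O(\psi)$. Fix this $b$, take $Q=0$, and let $c$ vary.

Each vertex $x$ is the unique optimal solution for all $c$ in a nonempty open cone. Here $H=0$ and $V$ is invertible. If $T\theta$ depends on $c$, then the vectors $c$ for which the formula can output $x$ lie between two parallel hyperplanes. Finitely many such sets cannot cover an open cone. So $x$ is output by a formula that does not depend on $c$. Each such formula has at most $(4p^4+1)^p$ outputs, and the bound follows.

(b) Given integers $0\le\alpha<\beta$ and $\gamma\ge2$, it is NP-complete to decide whether $t^2\equiv\alpha\pmod\beta$ for some integer $t$ with $0<t<\gamma$~\cite{MA}. Equivalently, we ask whether $\rho(t,u)=t^2-\beta u-\alpha$ vanishes at an integer point of $[1,\gamma-1]\times[0,\gamma^2]$. For $(t,u)$ in this rectangle, consider
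\[
\begin{aligned}
\min\ & t_1^2-t_2^2-\beta u_1+\beta u_2-2\alpha\xi\\
\text{s.t. }\ & t_1+t_2=t,\qquad u_1+u_2=u,\\
& 0\le t_1,u_1\le\gamma^2\xi,\qquad 0\le t_2,u_2\le\gamma^2(1-\xi),\qquad\xi\in\{0,1\}.
\end{aligned}
\]
There are exactly two feasible points. The one with $\xi=1$ has value $\rho-\alpha$, and the one with $\xi=0$ has value $-\rho-\alpha$. The optimal value is thus $-|\rho(t,u)|-\alpha$. Its maximum over the integer points of the rectangle equals $-\alpha$ if and only if the congruence is solvable.

(c) The system $x=t$, $tx-\beta u=\alpha$, $0\le u\le\gamma^2$ in integer variables $x,u$ is feasible for some integer $t\in[1,\gamma-1]$ if and only if the same congruence is solvable.
\end{proof}

\section{Conclusion and future directions.}\label{sec:conclude}
The value function of every MIQP is given exactly, wherever the optimum exists, by finitely many rounding formulas that depend only on the constraint matrix and the Hessian. In fixed dimension there are polynomially many, and they can be computed in polynomial time. They also supply the curvature test that makes cubic objectives tractable.

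Several questions remain. The true exponent of $\varphi$ in the length of the list lies between $p-1$ and $p$. The reduction in Theorem~\ref{thm:limits}(b) uses an indefinite objective, and we do not know whether worst-case sensitivity analysis is tractable for convex MIQPs in fixed dimension. Theorem~\ref{thm:cubic} needs a bounded feasible region, and we do not know how to treat cubics over unbounded polyhedra. Finally, it would be useful to learn whether a few formulas, generated on demand, can strengthen the copositive bounds of~\cite{CDX} on large instances.

\begin{thebibliography}{99}\small
\bibitem{AZ} A.~A. Ahmadi, J. Zhang. Complexity aspects of local minima and related notions. Adv. Math. 397, 108119 (2022).
\bibitem{AH} C. Ari, R. Hildebrand. Preprint on integer quadratic programming in fixed dimension. arXiv (2026). Cited from memory.
\bibitem{Ban} W. Banaszczyk. New bounds in some transference theorems in the geometry of numbers. Math. Ann. 296, 625--635 (1993).
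\bibitem{BHL} I. B\'ar\'any, R. Howe, L. Lov\'asz. On integer points in polyhedra: a lower bound. Combinatorica 12, 135--142 (1992).
\bibitem{BO} A. Basu, T. Oertel. Centerpoints: a link between optimization and convex geometry. SIAM J. Optim. 27, 866--889 (2017).
\bibitem{BJ} C.~E. Blair, R.~G. Jeroslow. The value function of an integer program. Math. Program. 23, 237--273 (1982).
\bibitem{Burer} S. Burer. On the copositive representation of binary and continuous nonconvex quadratic programs. Math. Program. 120, 479--495 (2009).
\bibitem{CKPW} M. Celaya, S. Kuhlmann, J. Paat, R. Weismantel. Improving the Cook et al.\ proximity bound given integral valued constraints. IPCO 2022; arXiv:2111.01782.
\bibitem{CDX} D. Cifuentes, S.~S. Dey, J. Xu. Sensitivity analysis for mixed binary quadratic programming. arXiv:2312.06714 (2023).
\bibitem{CGST} W. Cook, A.~M.~H. Gerards, A. Schrijver, \'E. Tardos. Sensitivity theorems in integer linear programming. Math. Program. 34, 251--264 (1986).
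\bibitem{CHKM} W. Cook, M. Hartmann, R. Kannan, C. McDiarmid. On integer points in polyhedra. Combinatorica 12, 27--37 (1992).
\bibitem{DHKW06} J.~A. De Loera, R. Hemmecke, M. K\"oppe, R. Weismantel. Integer polynomial optimization in fixed dimension. Math. Oper. Res. 31, 147--153 (2006).
\bibitem{DHKW08} J.~A. De Loera, R. Hemmecke, M. K\"oppe, R. Weismantel. FPTAS for optimizing polynomials over the mixed-integer points of polytopes in fixed dimension. Math. Program. 115, 273--290 (2008).
\bibitem{DDM} A. Del Pia, S.~S. Dey, M. Molinaro. Mixed-integer quadratic programming is in NP. Math. Program. 162, 225--240 (2017).
\bibitem{DHWZ} A. Del Pia, R. Hildebrand, R. Weismantel, K. Zemmer. Minimizing cubic and homogeneous polynomials over integers in the plane. Math. Oper. Res. 41, 511--530 (2016).
\bibitem{DM} A. Del Pia, M. Ma. Proximity in concave integer quadratic programming. Math. Program. 194, 871--900 (2022).
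\bibitem{DW} A. Del Pia, R. Weismantel. Integer quadratic programming in the plane. Proc. SODA, 840--846 (2014).
\bibitem{ES} F. Eisenbrand, G. Shmonin. Parametric integer programming in fixed dimension. Math. Oper. Res. 33, 839--850 (2008).
\bibitem{FW} M. Frank, P. Wolfe. An algorithm for quadratic programming. Naval Res. Logist. Quart. 3, 95--110 (1956).
\bibitem{Gomory} R.~E. Gomory. On the relation between integer and noninteger solutions to linear programs. Proc. Natl. Acad. Sci. USA 53, 260--265 (1965).
\bibitem{GS} F. Granot, J. Skorin-Kapov. Some proximity and sensitivity results in quadratic integer programming. Math. Program. 47, 259--268 (1990).
\bibitem{Grunbaum} B. Gr\"unbaum. Partitions of mass-distributions and of convex bodies by hyperplanes. Pacific J. Math. 10, 1257--1261 (1960).
\bibitem{HL} A.~C. Hayes, D.~G. Larman. The vertices of the knapsack polytope. Discrete Appl. Math. 6, 135--138 (1983).
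\bibitem{Kannan87} R. Kannan. Minkowski's convex body theorem and integer programming. Math. Oper. Res. 12, 415--440 (1987).
\bibitem{Kannan92} R. Kannan. Lattice translates of a polytope and the Frobenius problem. Combinatorica 12, 161--177 (1992).
\bibitem{KL} R. Kannan, L. Lov\'asz. Covering minima and lattice-point-free convex bodies. Ann. of Math. 128, 577--602 (1988).
\bibitem{LLS} J.~C. Lagarias, H.~W. Lenstra, C.~P. Schnorr. Korkin--Zolotarev bases and successive minima of a lattice and its reciprocal lattice. Combinatorica 10, 333--348 (1990).
\bibitem{Lenstra} H.~W. Lenstra. Integer programming with a fixed number of variables. Math. Oper. Res. 8, 538--548 (1983).
\bibitem{Lok} D. Lokshtanov. Parameterized integer quadratic programming: variables and coefficients. arXiv:1511.00310 (2015).
\bibitem{MA} K.~L. Manders, L. Adleman. NP-complete decision problems for binary quadratics. J. Comput. System Sci. 16, 168--184 (1978).
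\bibitem{PWW} J. Paat, R. Weismantel, S. Weltge. Distances between optimal solutions of mixed-integer programs. Math. Program. 179, 455--468 (2020).
\bibitem{Vavasis} S.~A. Vavasis. Quadratic programming is in NP. Inform. Process. Lett. 36, 73--77 (1990).
\bibitem{XB} G. Xu, S. Burer. Robust sensitivity analysis of the optimal value of linear programming. Optim. Methods Softw. 32, 1187--1205 (2017).
\bibitem{Zemmer} K. Zemmer. Integer polynomial optimization in fixed dimension. PhD thesis, ETH Z\"urich (2017).
\end{thebibliography}

\end{document}
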